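\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\Cl{\mathrm{Cl}}
\def\TT{\mathcal{T}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\DD{\mathcal{D}}
\def\dist{\mathrm{dist}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Stable Self-Shrinkers of Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stable oriented self-shrinkers of the mean curvature flow in codimension two. In every dimension $n$, an oriented, properly immersed, $F$-stable self-shrinker in $\R^{n+2}$ is a plane or a round sphere. As a consequence, the entropy of any oriented, properly immersed self-shrinker of codimension two can be lowered by a small perturbation, unless the shrinker is a round $\Sp^k\times\R^{n-k}$. This extends theorems of Colding and Minicozzi for hypersurfaces. A M\"obius band in $\R^4$ shows that the orientation is necessary.
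\end{abstract}
\maketitle

\section{Introduction}
A central question about any geometric flow is which of its singularities survive a perturbation. For the mean curvature flow, singularities are modeled on self-shrinkers \cite{Huisken90}. These are immersions $x:\Sigma^n\to\R^N$ whose mean curvature vector satisfies
\[H=-\frac{x^\perp}{2}.\]
In this paper, a \emph{shrinker} is always smooth, connected, without boundary and properly immersed. Shrinkers are the critical points of $F_{0,1}$, where
\[F_{y,\tau}(\Sigma)=(4\pi\tau)^{-n/2}\int_\Sigma e^{-\frac{|x-y|^2}{4\tau}}dv.\]
The entropy $\lambda(\Sigma)=\sup_{y,\tau}F_{y,\tau}(\Sigma)$ does not increase along the flow. So if a shrinker is perturbed to have smaller entropy, it cannot reappear as a singularity of the perturbed flow. A shrinker is called $F$-stable if translations and dilations account for all ways of decreasing $F_{0,1}$ to second order; see Definition \ref{defstable}.

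T. Colding and W. Minicozzi \cite{CM12} proved that hyperplanes and round spheres are the only $F$-stable embedded hypersurfaces. They deduced that the entropy can be lowered for every embedded shrinking hypersurface other than the cylinders $\Sp^k\times \R^{n-k}$. This is the foundation of the theory of generic mean curvature flow. Their proof rests on the fact that the first eigenfunction of a scalar operator has a sign. In higher codimension the stability operator is a system, and the corresponding question has remained open.

\begin{prob}\label{problem}
(cf. \cite{ALW14, AS13, LL15, CM20}) Classify the stable shrinkers of codimension greater than one.
\end{prob}

We solve this problem for oriented shrinkers of codimension two, in all dimensions.

\begin{theorem}\label{Fstabletheorem}
An oriented shrinker $\Sigma^n\to\R^{n+2}$ is $F$-stable if and only if it is an embedding onto one of the following:
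\begin{enumerate}
\item an $n$-plane through the origin;
\item the sphere of radius $\sqrt{2n}$ about the origin in a linear hyperplane.
\end{enumerate}
\end{theorem}

\begin{remark}
The second variation in higher codimension was computed by B. Andrews, H. Li and Y. Wei \cite{ALW14}, by C. Arezzo and J. Sun \cite{AS13}, and by Y.-I. Lee and Y.-K. Lue \cite{LL15}. The earlier classification and instability results that we know of need a special structure. They concern minimal submanifolds of spheres, shrinkers with parallel principal normal \cite{ALW14}, or Lagrangian shrinkers \cite{LL15, LZ17}. Without such a structure, Colding and Minicozzi \cite{CM20} bounded the entropy of a closed oriented $F$-stable surface in terms of its genus. To our knowledge, Theorem \ref{Fstabletheorem} is new already for closed surfaces in $\R^4$.
\end{remark}

\begin{remark}
We do not assume that $\Sigma$ is compact or embedded, and we impose no condition on its curvature or its ends.
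\end{remark}

We pass now to the entropy. Every shrinker can be written as $\Sigma_0\times\R^m$, where $\Sigma_0$ does not split off a line. By a round cylinder we mean an embedded $\Sp^k(\sqrt{2k})\times\R^{n-k}$, $1\leq k\leq n$, or an $n$-plane.

\begin{theorem}\label{entropytheorem}
Let $\Sigma=\Sigma_0\times\R^m$ be an oriented shrinker of codimension two which is not a round cylinder. Then there is a compactly supported variation $\Sigma_{0,s}$ of $\Sigma_0$ such that, for all small $s\neq0$,
\[\lambda(\Sigma_{0,s}\times\R^m)<\lambda(\Sigma).\]
\end{theorem}

For compact singularity models, this reads as follows.

\begin{coro}\label{closedcoro}
A closed oriented shrinker in $\R^{n+2}$ of dimension $n$ which locally minimizes the entropy is a round sphere.
\end{coro}

One may wonder whether the orientation is only a convenience. It is not.

\begin{prop}\label{mobiusprop}
There is an $F$-stable shrinking M\"obius band in $\R^4$.
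\end{prop}

\begin{remark}
This surface is one of the Lagrangian shrinkers of Y.-I. Lee and M.-T. Wang \cite{LW09}. As far as we recall, its stability has been announced by Braxton, T.-K. Lee and J. Zhu. We include a short proof and claim no novelty for it. We do not classify non-orientable shrinkers, and we do not treat singular shrinkers or codimension three and higher.
\end{remark}

Let us outline the argument. Its balancing step resembles the method by which X. Cao and H. Tran \cite{CT} showed that certain pinched four-manifolds are definite. They take two harmonic forms of opposite duality and combine powers of their norms, with a coefficient chosen to make the result orthogonal to the constants. The first eigenvalue of the Laplacian then gives a lower bound which is compatible with the Bochner formula only in the case of equality.

In our setting, $H$ takes the place of the constants and $F$-stability takes the place of the eigenvalue bound. The two forms correspond to an even and an odd solution of a Dirac equation, with values in the Clifford algebra of $\R^{n+2}$. The even solution is the Gaussian, and the odd one exists because an index vanishes. We balance them with coefficients in the Clifford algebra, so that all the normal variations generated by the combination are orthogonal to $H$. Where \cite{CT} uses a Kato inequality, we use an exact formula for the sum of the second variations, which is special to codimension two. The case of equality produces a parallel normal field, and this reduces the codimension.

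Several tools come from elsewhere. Testing stability with normal fields rotated by a right angle goes back to M. Micallef's work \cite{Micallef84} on minimal surfaces in $\R^4$. The Dirac operator of a submanifold is used as in C. B\"ar \cite{Bar98}; see \cite{Stryker26} for a recent application of spinors to stable minimal surfaces. The operator with a potential is of the type introduced by C. Callias \cite{Callias78}, and the use of an index to produce low eigenvalues is due to C. Vafa and E. Witten \cite{VW84}.

Section \ref{prem} fixes notation, describes the examples and records the basic estimates. In Section \ref{clifford}, we prove the integral identity and construct the odd solution. Theorem \ref{Fstabletheorem} is proved in Section \ref{stablesection}, and Theorem \ref{entropytheorem} and Corollary \ref{closedcoro} in Section \ref{entropysection}. Section \ref{mobiussection} deals with the M\"obius band.

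\section{Preliminaries}\label{prem}
Let $x:\Sigma^n\to\R^{n+2}$ be a shrinker. We write $e_1,\dots,e_n$ for a local orthonormal tangent frame, $A_{ij}$ for the normal-valued second fundamental form, and $H=\sum_iA_{ii}$. For a normal vector $V$, set $A^V=\la A,V\ra$. If $\Sigma$ is oriented, so is its normal bundle. In that case $\nu_1,\nu_2$ denotes a positive orthonormal normal frame, and $J$ is the parallel rotation given by $J\nu_1=\nu_2$, $J\nu_2=-\nu_1$.

\subsection{\textbf{Shrinkers and Stability}}
We use the notation
\[u=e^{-|x|^2/8},\qquad d\mu=u^2dv,\qquad \LL=\Delta-\tfrac12\nabla_{x^T}.\]
For normal fields, $(\cdot,\cdot)$, $\|\cdot\|$ and $\dist$ refer to $L^2(\mu)$.

A properly immersed shrinker is complete and real analytic, and it has Euclidean volume growth \cite{DX13}. Thus polynomials in $x$ are $\mu$-integrable. We fix cutoff functions $\chi_R=\chi(|x|/R)$, which have compact support, increase to $1$, and satisfy $|\nabla\chi_R|\leq C/R$. If $H\equiv0$, then $\Sigma$ is a smooth minimal cone, hence a plane.

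The shrinker equation is equivalent to $\LL x=-x/2$, and it implies $\LL|x|^2=2n-|x|^2$. Consequently,
\begin{equation}\label{moments}
\int_\Sigma x\,d\mu=0,\qquad \int_\Sigma x^\perp d\mu=0.
\end{equation}
The first identity is immediate. For the second, integrate $2x^T=\nabla_{\nabla|x|^2}\,x$ by parts in the two possible ways. This gives $2\int x^Td\mu=\frac12\int|x|^2x\,d\mu=\int|x|^2x\,d\mu$, so all three terms vanish.

The stability operator acts on normal fields by
\[LV=\Delta^\perp V-\tfrac12\nabla^\perp_{x^T}V+\mathcal{A}V+\tfrac12V,\qquad \mathcal{A}V=\sum_{i,j}\la A_{ij},V\ra A_{ij}.\]
We will work with the quadratic form of $\frac12-L$ and with the space of translations,
\[Q(V)=\int_\Sigma\big(|\nabla^\perp V|^2-|A^V|^2\big)d\mu,\qquad \TT=\{y^\perp:\ y\in\R^{n+2}\}.\]
The following facts are proved in \cite{CM12} for hypersurfaces and in \cite{ALW14, AS13, LL15} in any codimension. First,
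\begin{equation}\label{eigen}
LH=H,\qquad Ly^\perp=\tfrac12y^\perp.
\end{equation}
Second, let $\Sigma_s$ be the variation $x+sV$, where $V$ is normal and compactly supported, and let $y\in\R^{n+2}$, $h\in\R$. Then $F_{sy,1+sh}(\Sigma_s)$ is critical at $s=0$, and its second derivative $F''$ there satisfies
\begin{equation}\label{secondvar}
(4\pi)^{n/2}F''=Q(V)-\tfrac12\|V-y^\perp\|^2-2h(V,H)-h^2\|H\|^2.
\end{equation}

\begin{definition}\label{defstable}
A shrinker is $F$-stable if, for every compactly supported normal field $V$, there are $y$ and $h$ for which $F''\geq0$.
\end{definition}

By (\ref{eigen}) and (\ref{secondvar}), a shrinker is $F$-stable if the positive spectral subspace of $L$ is $\R H\oplus\TT$.

\subsection{\textbf{The Dirac Operator}}
Let $\Cl=\Cl^{\rm ev}\oplus\Cl^{\rm odd}$ be the real Clifford algebra of $\R^{n+2}$, with $y^2=-|y|^2$ for vectors $y$. It carries the inner product for which the monomials in an orthonormal basis are orthonormal. Left and right multiplication by a unit vector are both skew-symmetric and orthogonal. Define
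\[B_i=\frac12\sum_je_jA_{ij}\in\Cl.\]
Then $\sum_ie_iB_i=-H/2$. Also $[B_i,e_j]=A_{ij}$, and $[B_i,\nu]=-\sum_j\la A_{ij},\nu\ra e_j$ for normal $\nu$. So, if $\partial_i$ is the ordinary derivative along $e_i$, every tangent or normal field $Y$ satisfies $\partial_iY=\nabla_iY+[B_i,Y]$.

For a function $\varphi:\Sigma\to\Cl$, set
\[\nabla_i\varphi=\partial_i\varphi-B_i\varphi,\qquad D\varphi=\sum_ie_i\nabla_i\varphi=\sum_ie_i\partial_i\varphi+\tfrac12H\varphi.\]
This connection is metric and, for tangent or normal $Y$,
\begin{equation}\label{leibniz}
\nabla_i(Y\varphi)=(\nabla_iY)\varphi+Y\nabla_i\varphi.
\end{equation}
Hence $D$ is a Dirac operator in the sense of \cite[II.5]{LM89}. It is elliptic, it is symmetric with respect to $dv$, and it exchanges even and odd functions. It commutes with right multiplication by constants, while
\begin{equation}\label{Dx}
D(\varphi x)=(D\varphi)x+\Gamma\varphi,\qquad \Gamma\varphi:=\sum_ie_i\varphi e_i.
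\end{equation}
The shrinker equation and (\ref{Dx}) give
\begin{equation}\label{gaussian}
Du=-\tfrac14ux,\qquad D^2u+\Big(\frac{|x|^2}{16}-\frac n4\Big)u=0.
\end{equation}

When $\Sigma$ is oriented, $\omega=\nu_1\nu_2$ is globally defined. It commutes with tangent vectors, and (\ref{leibniz}) shows that left multiplication by $\omega$ is parallel. Thus, for normal $\nu$,
\begin{equation}\label{omega}
\omega^2=-1,\qquad \nu\omega=-J\nu,\qquad D(\omega\varphi)=\omega D\varphi.
\end{equation}

\subsection{\textbf{Examples}}\label{examples}
On a plane, $L=\LL+\frac12$ on each normal component. The eigenvalues of $-\LL$ are $0,\frac12,1,\dots$, so the positive subspace of $L$ is $\TT$ and the plane is $F$-stable.

Consider next the sphere of radius $\sqrt{2n}$ in a hyperplane $e^\perp$, with outer unit normal $\nu$. Here
\[L(f_1\nu+f_2e)=(\Delta f_1+f_1)\nu+(\Delta f_2+\tfrac12f_2)e.\]
The eigenvalues of $-\Delta$ are $0,\frac12,\frac{n+1}{n},\dots$, and the first two belong to the constant and the linear functions. The positive subspace of $L$ is therefore $\R H\oplus\TT$, and the sphere is $F$-stable.

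\subsection{\textbf{Basic Estimates}}
We begin by writing stability as an eigenvalue inequality.

\begin{lemma}\label{gap}
Let $\Sigma$ be an $F$-stable shrinker with $H\not\equiv0$. If $V$ is a smooth normal field with $V,\nabla^\perp V\in L^2(\mu)$, then $A^V\in L^2(\mu)$ and
\[Q(V)+\frac{(V,H)^2}{\|H\|^2}\geq\frac12\dist(V,\TT)^2.\]
\end{lemma}
\begin{proof}
If $V$ has compact support, maximize (\ref{secondvar}) over $y$ and $h$. In general, apply this to $\chi_RV$ and let $R\to\infty$. The term containing $A$ converges monotonically, and the other terms have finite limits.
\end{proof}

The next lemma will settle the case of equality.

\begin{lemma}\label{TJT}
Let $\Sigma$ be an oriented $F$-stable shrinker with $H\not\equiv0$. If $V\in\TT$ and $JV\in\TT$, then $V\equiv0$.
\end{lemma}
\begin{proof}
Suppose $V\not\equiv0$. By analyticity, $V\neq0$ on a dense set. Since $J$ is parallel, (\ref{eigen}) gives
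\[[\mathcal{A},J]V=L(JV)-J(LV)=0.\]
The commutator $[\mathcal{A},J]$ is a trace-free symmetric endomorphism of a plane, so at each point it is zero or invertible. Hence it vanishes identically, and $L(JH)=JH$. An integration by parts yields
\[Q(\chi_RJH)=\int_\Sigma\Big(|\nabla\chi_R|^2-\frac12\chi_R^2\Big)|H|^2d\mu,\]
which is negative for large $R$. As $\la JH,H\ra=0$ pointwise, this contradicts Lemma \ref{gap}.
\end{proof}

We will also need the Bochner formula for $D$ in the following form.

\begin{lemma}\label{bochner}
For compactly supported $\varphi:\Sigma\to\Cl$,
\[\int_\Sigma|D\varphi|^2dv=\int_\Sigma\Big(|\nabla\varphi|^2-\sum_i|B_i\varphi|^2+\frac14|H|^2|\varphi|^2\Big)dv.\]
\end{lemma}
\begin{proof}
The connection $\partial=\nabla+B$ is flat, and $\nabla_iB_j=\nabla_jB_i$ by the Codazzi equation. So the curvature of $\nabla$ is $-[B_i,B_j]$, and the general Bochner formula \cite[II.8]{LM89} reads
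\[D^2=\nabla^*\nabla-\sum_{i\neq j}e_ie_jB_iB_j=\nabla^*\nabla-\sum_{i,j}e_ie_jB_iB_j-\sum_iB_i^2.\]
Using $e_jB_i=B_ie_j-A_{ij}$, we find
\[\sum_{i,j}e_ie_jB_iB_j=\Big(\sum_ie_iB_i\Big)^2-2\sum_jB_j^2=-\frac14|H|^2-2\sum_jB_j^2.\]
Therefore $D^2=\nabla^*\nabla+\frac14|H|^2+\sum_iB_i^2$. Left multiplication by $B_i$ is skew-symmetric, and the lemma follows.
\end{proof}

\section{Clifford-Valued Functions}\label{clifford}
This section relates the second variation to $D$ and produces an odd partner for the Gaussian. Neither stability nor an orientation is needed here.

Let $\HH\subset L^2(\Sigma,dv;\Cl)$ be the completion of $C_c^\infty(\Sigma;\Cl)$ in the norm whose square is $\int(|D\varphi|^2+(1+|x|^2)|\varphi|^2)dv$. On $\HH$ we consider the continuous quadratic form
\[P(\varphi)=\int_\Sigma\Big(|D\varphi|^2+\Big(\frac{|x|^2}{16}-\frac n4\Big)|\varphi|^2\Big)dv.\]
Fix an orthonormal basis $\{\psi_\alpha\}$ of $\Cl$. Each $\varphi$ generates normal fields $V_\alpha[\varphi]$, defined by
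\begin{equation}\label{defV}
\la V_\alpha[\varphi],\nu\ra=u^{-1}\la\nu\varphi,\psi_\alpha\ra\qquad\text{for all normal vectors }\nu.
\end{equation}
Observe that
\begin{equation}\label{normV}
\sum_\alpha\|V_\alpha[\varphi]\|^2=2\int_\Sigma|\varphi|^2dv.
\end{equation}
When their second variations are added up, the second fundamental form drops out.

\begin{prop}\label{trace}
Let $\Sigma^n\to\R^{n+2}$ be a shrinker. For every $\varphi\in C_c^\infty(\Sigma;\Cl)$,
\[\sum_\alpha Q(V_\alpha[\varphi])=2P(\varphi).\]
\end{prop}
\begin{proof}
Write $\varphi=ut$ and $V_\alpha=V_\alpha[\varphi]$. To begin with,
\begin{equation}\label{potential}
\sum_\alpha|A^{V_\alpha}|^2=\sum_{i,j}|A_{ij}t|^2=|A|^2|t|^2.
\end{equation}
Choose a local orthonormal normal frame $\nu_1,\nu_2$ with $\nabla^\perp\nu_r=0$ at a given point. At that point, (\ref{leibniz}) gives
\[\la\nabla_i^\perp V_\alpha,\nu_r\ra=\la\partial_i(\nu_rt),\psi_\alpha\ra=\la\nu_r\nabla_it+B_i\nu_rt,\psi_\alpha\ra.\]
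Split $B_i=B_{i,1}+B_{i,2}$, where $B_{i,r}=\frac12\sum_j\la A_{ij},\nu_r\ra e_j\nu_r$, and put $C_i=B_{i,2}-B_{i,1}$. The vector $\nu_r$ anticommutes with $B_{i,r}$ and commutes with the other summand. Hence $B_i\nu_1=\nu_1C_i$ and $B_i\nu_2=-\nu_2C_i$, so that
\[\sum_\alpha|\nabla_i^\perp V_\alpha|^2=|\nabla_it+C_it|^2+|\nabla_it-C_it|^2=2|\nabla_it|^2+2|C_it|^2.\]
Each $B_{i,r}$ is a product of two vectors. By the parallelogram law,
\[|C_it|^2+|B_it|^2=2|B_{i,1}t|^2+2|B_{i,2}t|^2=\frac12\sum_j|A_{ij}|^2|t|^2.\]
We sum over $i$ and subtract (\ref{potential}) to get
\begin{equation}\label{sumQ}
\sum_\alpha Q(V_\alpha)=2\int_\Sigma\Big(|\nabla t|^2-\sum_i|B_it|^2\Big)u^2dv.
\end{equation}

It remains to remove the weight. We have
\[\int_\Sigma|\nabla t|^2u^2dv=\int_\Sigma\Big(|\nabla\varphi|^2+\frac{\Delta u}{u}|\varphi|^2\Big)dv.\]
Since $\Delta|x|^2=2n-|x^\perp|^2$,
\[\frac{\Delta u}{u}=\frac{|x^T|^2}{16}+\frac{|x^\perp|^2}{8}-\frac n4=\frac{|H|^2}{4}+\frac{|x|^2}{16}-\frac n4.\]
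Substituting into (\ref{sumQ}) and applying Lemma \ref{bochner} finishes the proof.
\end{proof}

By (\ref{gaussian}), the Gaussian is an even solution of a Dirac equation with a potential. We now show that the adjoint equation always has an odd solution.

\begin{prop}\label{partner}
Let $\Sigma^n\to\R^{n+2}$ be a shrinker. There is a smooth nonzero $\varphi\in\HH$, with values in $\Cl^{\rm odd}$, such that
\begin{equation}\label{oddeq}
D\varphi=\tfrac14\varphi x.
\end{equation}
It satisfies
\begin{equation}\label{Pneg}
P(\varphi)=-\frac18\int_\Sigma\sum_i|e_i\varphi+\varphi e_i|^2dv\leq0.
\end{equation}
\end{prop}
\begin{proof}
For $c\in\R\setminus\{0\}$ and $y\in\R^{n+2}$, define
\[\DD_{c,y}\varphi=D\varphi+c\,\varphi(x-y).\]
Its formal adjoint is $\DD_{-c,y}$. Right multiplication by $x-y$ is skew-symmetric, so (\ref{Dx}) implies
\[2\int_\Sigma\la D\varphi,\varphi(x-y)\ra dv=\int_\Sigma\la\Gamma\varphi,\varphi\ra dv\]
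for compactly supported $\varphi$. By density, every $\varphi\in\HH$ satisfies
\begin{equation}\label{callias}
\int_\Sigma|\DD_{c,y}\varphi|^2dv=\int_\Sigma\Big(|D\varphi|^2+c^2|x-y|^2|\varphi|^2+c\la\Gamma\varphi,\varphi\ra\Big)dv.
\end{equation}
Note that $|\la\Gamma\varphi,\varphi\ra|\leq n|\varphi|^2$.

The inclusion $\HH\subset L^2$ is compact, by local elliptic estimates, Rellich's theorem and the properness of $x$. By (\ref{callias}), the norm of $\HH$ is controlled by the $L^2$ norms of $\DD_{c,y}\varphi$ and $\varphi$. Hence $\DD_{c,y}:\HH\to L^2$ has closed range and finite-dimensional kernel.

Suppose that $\varphi\in L^2$ is orthogonal to the range. Then $\varphi$ is smooth and $\DD_{-c,y}\varphi=0$. For $\zeta=\chi_R-\chi_{R'}$ we have $|\DD_{-c,y}(\zeta\varphi)|=|\nabla\zeta||\varphi|$. So (\ref{callias}) shows that $\chi_R\varphi$ is Cauchy in $\HH$ as $R\to\infty$, and $\varphi\in\HH$. It follows that
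\[\DD_{c,y}:\HH^{\rm ev}\to L^2(\Sigma,dv;\Cl^{\rm odd})\]
is a Fredholm operator whose cokernel is the kernel of $\DD_{-c,y}$ on $\HH^{\rm odd}$. It depends continuously on $(c,y)$ in the operator norm. Thus its index is the same for all $c>0$ and all $y$.

The set $x(\Sigma)$ is closed and has measure zero, so there is a point $y$ at a distance $\rho>0$ from it. If $c>n/\rho^2$, then (\ref{callias}) shows that $\DD_{c,y}$ and $\DD_{-c,y}$ are both injective. Therefore the index is zero.

Now take $c=\frac14$ and $y=0$. By (\ref{gaussian}) and the volume growth, $u$ belongs to $\HH^{\rm ev}$ and lies in the kernel. So the cokernel is nontrivial, which gives (\ref{oddeq}). Finally, (\ref{callias}) with $c=-\frac14$ and $y=0$ says that
\[0=P(\varphi)+\frac14\int_\Sigma\big(n|\varphi|^2-\la\Gamma\varphi,\varphi\ra\big)dv.\]
Since $|e_i\varphi+\varphi e_i|^2=2|\varphi|^2-2\la e_i\varphi e_i,\varphi\ra$, this is (\ref{Pneg}).
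\end{proof}

\section{$F$-Stable Shrinkers}\label{stablesection}
Here we balance the two solutions against each other and prove Theorem \ref{Fstabletheorem}. The role of the average is played by the continuous linear map
\[M:\HH\to\Cl,\qquad M(\varphi)=\int_\Sigma u\,x^\perp\varphi\,dv.\]
Indeed, by (\ref{defV}),
\begin{equation}\label{average}
(V_\alpha[\varphi],H)=-\tfrac12\la M(\varphi),\psi_\alpha\ra.
\end{equation}

\begin{prop}\label{positive}
Let $\Sigma^n\to\R^{n+2}$ be an oriented $F$-stable shrinker with $H\not\equiv0$. If $\varphi\in\HH$ satisfies
\[M(\varphi)=M(\omega\varphi)=0\qquad\text{and}\qquad P(\varphi)\leq0,\]
then $\varphi=0$.
\end{prop}
\begin{proof}
Lemma \ref{gap}, Proposition \ref{trace} and (\ref{average}) give
\[2P(\phi)+\frac{|M(\phi)|^2}{4\|H\|^2}\geq\frac12\sum_\alpha\dist(V_\alpha[\phi],\TT)^2\]
for $\phi\in C_c^\infty(\Sigma;\Cl)$. By (\ref{normV}), both sides are continuous on $\HH$, so the inequality holds for all $\phi\in\HH$.

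By (\ref{omega}), we have $\omega\varphi\in\HH$, $P(\omega\varphi)=P(\varphi)$ and $V_\alpha[\omega\varphi]=JV_\alpha[\varphi]$. Taking $\phi=\varphi$ and then $\phi=\omega\varphi$, we see that $V_\alpha[\varphi]$ and $JV_\alpha[\varphi]$ both lie in $\TT$. By Lemma \ref{TJT}, every $V_\alpha[\varphi]$ vanishes. Then $\varphi=0$ by (\ref{normV}).
\end{proof}

The following is the main step of the classification.

\begin{theorem}\label{parallel}
Let $\Sigma^n\to\R^{n+2}$ be an oriented $F$-stable shrinker. Then $\Sigma$ carries a nonzero parallel normal field.
\end{theorem}
\begin{proof}
The statement is clear for a plane, so assume $H\not\equiv0$. By (\ref{gaussian}) and (\ref{omega}), the functions
\[uc_1+u\omega c_2,\qquad c_1,c_2\in\Cl,\]
belong to $\HH$ and are annihilated by $D^2+\frac{|x|^2}{16}-\frac n4$. Hence they lie in the null space of the bilinear form of $P$. Adding one of them to an element of $\HH$ does not change the value of $P$.

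Consider the vector $v=\int_\Sigma Jx^\perp d\mu\in\R^{n+2}$. By (\ref{moments}) and (\ref{omega}),
\[M(uc)=0,\qquad M(u\omega c)=-vc\qquad\text{for all }c\in\Cl.\]
If $v=0$, then $u$ itself would violate Proposition \ref{positive}. So $v\neq0$, and therefore $v$ is invertible in $\Cl$.

Let $\varphi$ be the odd solution of Proposition \ref{partner}, and set
\[\tilde\varphi=\varphi+uc_1+u\omega c_2,\qquad c_1=v^{-1}M(\omega\varphi),\quad c_2=v^{-1}M(\varphi).\]
Since $\omega\tilde\varphi=\omega\varphi+u\omega c_1-uc_2$, this choice gives
\[M(\tilde\varphi)=M(\omega\tilde\varphi)=0.\]
Moreover $P(\tilde\varphi)=P(\varphi)\leq0$. Proposition \ref{positive} yields $\tilde\varphi=0$, and in particular $P(\varphi)=0$.

Thus equality holds in (\ref{Pneg}), and $\varphi$ anticommutes with every $e_i$. At a point, expand $\varphi$ in the odd monomials of the basis $e_1,\dots,e_n,\nu_1,\nu_2$. An odd monomial commutes with $e_i$ if it contains $e_i$, and anticommutes with it otherwise. So only the monomials $\nu_1$ and $\nu_2$ occur. In other words, $\varphi=u\xi$ for a normal field $\xi\not\equiv0$. By (\ref{leibniz}) and (\ref{gaussian}),
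\[D(\xi u)=u\sum_ie_i\nabla_i^\perp\xi-\xi Du=u\sum_ie_i\nabla_i^\perp\xi+\frac14\varphi x.\]
Comparing with (\ref{oddeq}), we get $\sum_ie_i\nabla_i^\perp\xi=0$. The products $e_i\nu_r$ are linearly independent, so $\nabla^\perp\xi=0$.
\end{proof}

We can now complete the classification. As $\Sigma$ is only immersed, we give a direct argument for the hypersurface case as well.

\begin{proof}(\textbf{of Theorem \ref{Fstabletheorem}})
The plane and the sphere are $F$-stable by Section \ref{examples}. Conversely, let $\Sigma$ be oriented and $F$-stable with $H\not\equiv0$. We rescale $\mu$ to be a probability measure, which does not affect Lemma \ref{gap}.

By Theorem \ref{parallel}, and since $J$ is parallel, the parallel normal fields form a two-dimensional space. It contains a unit field $e$ with $(e,H)=0$. Lemma \ref{gap} gives $-\int|A^e|^2d\mu\geq0$. So $A^e=0$, the vector $e$ is constant, and $\la x,e\ra=-2\la H,e\ra=0$. Thus $\Sigma$ is a hypersurface of $e^\perp$ with unit normal $\nu=Je$. Put
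\[\sigma=\la x,\nu\ra,\qquad b=\int_\Sigma\nu\,d\mu,\qquad d^2=\dist(\nu,\TT)^2=\min_a\int_\Sigma(1-\la a,\nu\ra)^2d\mu.\]

Lemma \ref{gap} with $V=\nu$ shows that $|A|\in L^2(\mu)$ and
\[\frac{(\int\sigma\,d\mu)^2}{\int\sigma^2d\mu}\geq\int_\Sigma|A|^2d\mu+\frac{d^2}{2}.\]
Next, apply it to $V=\la a,\nu\ra e$ and sum over an orthonormal basis of vectors $a$. The result is
\[\int_\Sigma|A|^2d\mu\geq\frac{1-|b|^2}{2}.\]
On the other hand, $\int\sigma\nu\,d\mu=0$ by (\ref{moments}). Hence $\int\sigma\,d\mu=\int\sigma(1-\la a,\nu\ra)d\mu$ for every $a$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{chain}
\frac{(\int\sigma\,d\mu)^2}{\int\sigma^2d\mu}\leq d^2\leq1-2|b|^2+\int_\Sigma\la b,\nu\ra^2d\mu\leq1-|b|^2.
\end{equation}
Together, the last three displays force equality throughout (\ref{chain}). If $b\neq0$, equality in the last step makes $\nu$ constant, and then $H\equiv0$. So $b=0$ and $(\int\sigma\,d\mu)^2=\int\sigma^2d\mu$. This means that $\sigma$ is a nonzero constant, and $LH=H$ becomes $|A|^2=\frac12$.

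Now let $V=\la a,x\ra\nu$. Since $\LL x=-x/2$, we have $Q(V)=0$ and $(V,H)=0$. By Lemma \ref{gap}, $V\in\TT$, so $V$ is bounded. Therefore $x$ is bounded and $\Sigma$ is compact. At a maximum or a minimum of $|x|^2$ we have $x^T=0$, and so $|x|=|\sigma|$. Hence $|x|$ is constant, and $\LL|x|^2=2n-|x|^2$ shows that it equals $\sqrt{2n}$.

Thus $x$ is a covering of the round sphere in $e^\perp$. For $n\geq2$ it is a diffeomorphism. For $n=1$, let $k$ be its degree and $s$ the arclength. The field $V=\cos\big(s/(k\sqrt2)\big)e$ is orthogonal to $H$ and $\TT$, and $Q(V)=\|V\|^2/(2k^2)$. By Lemma \ref{gap}, $k=1$.
\end{proof}

\section{Entropy}\label{entropysection}
To pass from $F$-instability to the entropy, we follow the argument of Colding and Minicozzi \cite{CM12} for embedded hypersurfaces. We give the details, since we need it for immersions of higher codimension.

\begin{lemma}\label{lower}
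Let $\Sigma$ be a shrinker of positive dimension which does not split off a line and is not $F$-stable. Then there is a compactly supported variation with $\lambda(\Sigma_s)<\lambda(\Sigma)$ for all small $s\neq0$.
\end{lemma}
\begin{proof}
Choose a compactly supported $V$ for which (\ref{secondvar}) is negative for all $y$ and $h$. Let $\Sigma_s$ be given by $x+sV$, and set
\[G(y,\tau,s)=F_{y,\tau}(\Sigma_s),\qquad \lambda_0=G(0,1,0).\]
As $\Sigma$ does not split, $H\not\equiv0$ and $y^\perp\not\equiv0$ for $y\neq0$. So, by (\ref{secondvar}), $(0,1,0)$ is a critical point of $G$ with negative definite Hessian. Let $U=\{|y|^2+|\tau-1|<\epsilon\}$. For small $\epsilon$,
\begin{equation}\label{localmax}
G<\lambda_0\quad\text{on}\quad\big(\overline U\times[-\epsilon,\epsilon]\big)\setminus\{(0,1,0)\}.
\end{equation}

Apply Huisken's monotonicity formula \cite{Huisken90} to the flow $\sqrt{-t}\,\Sigma$, centered at the space-time point $(y,\tau-1)$, and put $t=-r^{-2}$. It says that $F_{ry,1+r^2(\tau-1)}(\Sigma)$ is non-increasing for $r\in(0,1]$. If $(y,\tau)\notin U$, this path meets $\partial U$. So there is $\delta>0$ such that
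\begin{equation}\label{outside}
G(y,\tau,0)\leq\lambda_0-\delta\qquad\text{for all }(y,\tau)\notin U.
\end{equation}
In particular, $\lambda(\Sigma)=\lambda_0$.

In view of (\ref{localmax}), it suffices to show that $G\leq\lambda_0-\delta/2$ outside $U$ when $s$ is small. Suppose that this fails along a sequence $(y_i,\tau_i)\notin U$, $s_i\to0$. After passing to a subsequence, there are two cases.

If $\tau_i$ is bounded away from zero, or if $|y_i|\to\infty$, then the Gaussian kernels are uniformly bounded in $C^1$ near the image of the support of $V$. Then $G(y_i,\tau_i,s_i)-G(y_i,\tau_i,0)\to0$, which contradicts (\ref{outside}).

Otherwise $\tau_i\to0$ and $y_i\to y_0$. By properness, $x^{-1}(y_0)$ consists of finitely many points, say $k\geq0$. The complement of small discs around them contributes $o(1)$ to $G(y_i,\tau_i,s_i)$. On each disc, $\Sigma_{s_i}$ is a graph over a plane, and its slope is as small as we wish if the disc is small and $i$ is large. Therefore
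\[\limsup_{i\to\infty}G(y_i,\tau_i,s_i)\leq k=\lim_{\tau\to0}G(y_0,\tau,0)\leq\lambda_0-\delta,\]
which is again a contradiction.
\end{proof}

\begin{proof}(\textbf{of Theorem \ref{entropytheorem}})
Since $\Sigma$ is not a round cylinder, $\Sigma_0$ is an oriented shrinker of positive dimension and codimension two, and it is neither a plane nor an embedded round sphere. By Theorem \ref{Fstabletheorem}, it is not $F$-stable. Lemma \ref{lower} applies to it, and taking the product with $\R^m$ does not change the entropy.
\end{proof}

\begin{proof}(\textbf{of Corollary \ref{closedcoro}})
A closed shrinker has $m=0$, and the sphere is the only closed round cylinder. Now use Theorem \ref{entropytheorem}.
\end{proof}

\section{A Non-Orientable Shrinker}\label{mobiussection}
We conclude with the example that shows the need for an orientation. Following \cite{LW09}, let
\[x(r,\theta)=\big(\cosh r\,e^{2i\theta},\ \sqrt2\sinh r\,e^{-i\theta}\big)\in\mathbb{C}^2.\]
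This map is invariant under $(r,\theta)\mapsto(-r,\theta+\pi)$ and defines a proper Lagrangian M\"obius band $\Sigma$. Its metric is $w(dr^2+2d\theta^2)$, where $w=2+3\sinh^2r$. With $f=|x|^2/4=(1+3\sinh^2r)/4$, the operator $-\LL$ acts on $\eta(r)e^{ik\theta}$ through
\[\ell_k\eta=\frac1w\Big(-\eta''+f'\eta'+\frac{k^2}{2}\eta\Big).\]
A direct computation gives
\begin{equation}\label{table}
\begin{gathered}
\ell_1\sinh r=\tfrac12\sinh r,\qquad \ell_2\cosh r=\tfrac12\cosh r,\\
\ell_0(\sinh^2r-1)=\sinh^2r-1,\\
\ell_3\sinh2r=\sinh2r,\qquad \ell_4\cosh^2r>\cosh^2r.
\end{gathered}
\end{equation}
The first line says that $\LL x=-x/2$, so $\Sigma$ is a shrinker.

\begin{proof}(\textbf{of Proposition \ref{mobiusprop}})
As in \cite{LZ17}, identify a normal field $V=iY$ with the one-form dual to the tangent field $Y$. The Gauss equation and the symmetry of the cubic form of a Lagrangian give
\[(\mathrm{Ric}+\nabla^2f)(Y,Y)=\tfrac12|Y|^2-|A^V|^2.\]
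By the weighted Bochner formula, $L=1-\Delta_\mu$, where $\Delta_\mu\geq0$ is the Hodge Laplacian of the measure $\mu$. So we must show that the spectral subspace of $\Delta_\mu$ on one-forms for $[0,1)$ is $\R H\oplus\TT$. This space has dimension five, and it is contained in the spectral subspace by (\ref{eigen}). It is therefore enough to bound the dimension of the latter by five.

An $L^2(\mu)$ harmonic one-form is closed. If it is exact, then it vanishes, because an $\LL$-harmonic function of finite energy is constant when $\Sigma$ is complete and $\mu$ is finite. So the kernel of $\Delta_\mu$ has dimension at most $b_1(\Sigma)=1$. By the Hodge decomposition, the rest of the spectrum comes from functions and from two-forms.

For a function $\eta(r)e^{ik\theta}$, the parity of $\eta$ is that of $k$. We thus consider $\ell_k$ on $r\geq0$, with the Neumann condition for even $k$ and the Dirichlet condition for odd $k$. The spectrum is discrete. The function $\sinh^2r-1$ has exactly one zero there, so the second eigenvalue of $\ell_0$ is $1$. By the min-max principle, the second eigenvalue of every $\ell_k$ is at least $1$. The positive solutions and supersolutions in (\ref{table}) show that the first eigenvalue is $\frac12$ for $|k|=1,2$, and at least $1$ for $|k|\geq3$. Hence the nonconstant functions contribute exactly four dimensions.

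For a two-form $\eta(r)e^{ik\theta}\,w\,dr\wedge d\theta$, the parity of $\eta$ is opposite to that of $k$. Here $\Delta_\mu$ acts through
\[\ell_k+\Delta f=\ell_0+1+\frac{k^2-1}{2w}.\]
This operator is at least $1$ if $k\neq0$. If $k=0$, then $\eta$ is odd, and the same bound follows from the positive supersolution $\sinh r$ on $r>0$, since
\[\Big(\ell_0-\frac1{2w}\Big)\sinh r=\frac{3\sinh^3r}{2w}\geq0.\]
So the two-forms contribute nothing, and $\Sigma$ is $F$-stable.
\end{proof}

\end{document}
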